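\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\tei}{Teichm\"uller}
\newcommand{\qc}{quasiconformal}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\db}{\bar\partial}

\title[Escaping singular orbits without growth conditions]
{Infinite-dimensional Thurston theory\\ for all entire functions of finite type:\\ escaping singular orbits without growth conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in the parameter space of \emph{every} transcendental entire function with finitely many singular values, the singular values can be made to escape with prescribed, non-overlapping external addresses and potentials. Nothing is assumed about the order of growth, the number or shape of the tracts, or the existence of dynamic rays. The function is obtained from the unique fixed point of Thurston's $\sigma$-map on an infinite-dimensional \tei\ space. The main step is an a priori bound for Thurston iteration which uses no upper estimate on the function.
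\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Motivation from transcendental dynamics}
The study of polynomial parameter spaces begins with the fact that escaping critical values can be placed at prescribed positions in B\"ottcher coordinates. Let $f_0$ be a transcendental entire function of \emph{finite type}, that is, with finitely many singular values. Its \emph{parameter space} consists of the entire functions $\alpha\circ f_0\circ\beta^{-1}$ with $\alpha,\beta$ \qc\ \cite{EL}. Bogdanov \cite{B1} asked the following question, phrased there for escape on dynamic rays.

\smallskip
($\star$) \emph{Does every such parameter space contain a function whose singular values escape with prescribed external addresses and potentials?}
\smallskip

The answer is positive for the exponential family \cite{F,FRS,B1} and for compositions of a polynomial with the exponential \cite{B2,B3,B4}. The most general result we know is \cite{B5}. It treats functions with an ``asymptotic area property'', which says that the tracts nearly fill a neighborhood of $\infty$, at a rate that has to outweigh the growth of the function. It also requires the post-singular points to be separated from each other. A general function of finite type has no such properties. It may grow arbitrarily fast and have infinitely many thin tracts. In this article we remove all conditions on the function.

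\subsection*{Infinite-dimensional Thurston theory}
A \emph{model} is a map $f=\lambda\circ f_0$, where $\lambda$ is \qc\ and equal to the identity near $\infty$. Let $P$ be the union of its singular orbits. As in the theorem of Thurston \cite{DH}, entire functions equivalent to $f$ come from fixed points of a pull-back map $\sigma$ on the \tei\ space $\T_f$ of $\C\setminus P$. For finite $P$ the existence problem was solved in \cite{HSS} for exponential maps, and recently by van Strien \cite{vS} in general. For rational maps with attracted critical orbits it was solved in \cite{CT}. In our case both $P$ and the degree are infinite.

We call a model \emph{admissible} if its singular orbits escape fast and no two marked points escape in the same way (Definition~\ref{def:adm}). These are conditions on the orbits only. Write $J_R=\{z:\abs{f_0^n(z)}\ge R\text{ for all }n\ge0\}$.

\begin{thm}[Realization]\label{thm:main}
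Let $f=\lambda\circ f_0$ be an admissible model, where $f_0$ is any transcendental entire function of finite type.
\begin{enumerate}
\item The map $\sigma$ has exactly one fixed point in $\T_f$. Every orbit of $\sigma$ converges to it relative to each finite subset of $P$.
\item Consequently $f$ is Thurston equivalent, through \qc\ maps, to an entire function $g$, and $g$ is unique up to affine conjugacy.
\item The fixed point has a \qc\ representative $\varphi$ such that $g\circ\varphi=\varphi\circ f$ on $P\cup J_R$ for some $R$.
\end{enumerate}
\end{thm}

\subsection*{Maps close to the identity}
Earlier proofs build an invariant subset of $\T_f$ from explicit estimates, and this is where the geometry of $f_0$ enters. We argue by contradiction. We introduce a family $\B$ of homeomorphisms that move points very little but have unbounded dilatation. The size $\kappa(x)$ of a point $x\in\T_f$ is the dilatation that remains after a map from $\B$ is factored out. A bounded amount of dilatation supported near $\infty$ is absorbed into $\B$ by one pull-back (Section~\ref{sec:B}). So $\sigma$ decreases a large $\kappa$, unless an extremal quadratic differential keeps a definite mass in a bounded region.

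\subsection*{Spiders with short legs}
To exclude this, we show that when $\kappa$ reaches a large record value, every fixed curve is short compared with $\sqrt\kappa$ (Section~\ref{sec:spiders}). We homotope the curve into a spider whose legs are lifts of straight segments in a conformal coordinate near $\infty$. The growth of $f_0$ enters the extremal lengths of the legs only as an additive constant. This constant may be enormous, but it is negligible as $\kappa\to\infty$.

Spiders come from \cite{HS,F,B1}, and legs carrying geometric bounds appear in \cite{B5}. Extremal length estimates for unbounded orbits of $\sigma$ are central in \cite{vS}, for finite $P$. The nested domains containing our legs go back to \cite{RS,BRS}. Lemma~\ref{lem:motion} is a non-autonomous version of a construction of Rempe \cite{Re}.

\subsection*{Classification Theorem}
External addresses and potentials for an arbitrary $f_0$ are defined in Subsection~\ref{sub:esc}. As in \cite{Re}, they are carried to other functions of the parameter space by a \qc\ conjugacy near $\infty$.

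\begin{thm}[Classification Theorem]\label{thm:class}
Let $f_0$ be a transcendental entire function with singular values $v_1,\dots,v_k$. Let $z_1,\dots,z_k$ have disjoint orbits that avoid the singular values. Suppose that, for some $m$, the points $f_0^n(z_i)$ with $n\ge m$ escape with a potential, and that no two of them have both the same address and the same potential. Let $\lambda$ be a \emph{capture}: a compactly supported \qc\ map with $\lambda(v_i)=z_i$ that fixes the points $f_0^n(z_i)$, $n\ge1$.

Then the parameter space of $f_0$ contains a function $g$, unique up to affine conjugacy, that is \qc ly Thurston equivalent to $\lambda\circ f_0$. There is a \qc\ map $\varphi$ conjugating $f_0$ to $g$ on the orbits of the $z_i$ and on some $J_R$, and the singular values of $g$ are $\varphi(z_1),\dots,\varphi(z_k)$. If $z_i$ lies on a ray tail whose forward images are fixed pointwise by $\lambda$, then $\varphi(z_i)$ lies on a ray tail of $g$.
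\end{thm}

Captures always exist. Periodic addresses are allowed, and different orbits may come arbitrarily close to each other. Two cases are not covered: orbits that escape too slowly to be admissible (for infinite order this can happen even on rays), and pairs of orbits with the same address and potential. We do not know whether Theorem~\ref{thm:main} holds for them in this generality.

\section{Prerequisites}

We write $\D_r=\{\abs z<r\}$, $W_r=\{\abs z>r\}$, $\D=\D_1$, $W=W_1$, and $\mathbb H$ for the right half-plane. Hyperbolic lengths refer to the metric $\abs{dz}/(\abs z\log\abs z)$ of $W$ or to its lift to $\mathbb H$. Homeomorphisms preserve orientation, and their convergence is locally uniform. We put $R_0=e^8$.

\subsection{Escaping dynamics}\label{sub:esc}
After conjugating by $z\mapsto cz$, the singular values of $f_0$ and the point $f_0(0)$ lie in $\D$. The components of $f_0^{-1}(W)$, called \emph{tracts}, are simply connected, omit $0$, and cover $W$. Koebe's theorem gives the estimate of \cite{EL}:
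\begin{equation}\label{eq:EL}
\abs{f_0'(z)}\ge\frac{\abs{f_0(z)}\log\abs{f_0(z)}}{2\abs z}\qquad\text{if }f_0(z)\in W.
\end{equation}
For a tract $T$ let $M_T(r)$ be the maximum of $\abs{f_0}$ on $\overline T\cap\overline{\D}_r$, or $1$ if this set is empty. Integrate \eqref{eq:EL} along the lift of a radial ray, starting at a maximum point. This gives
\begin{equation}\label{eq:M}
\log M_T(r')\ge(r'/r)^{1/2}\log M_T(r)\qquad(r'>r).
\end{equation}
Fix an arc from $\partial\D$ to $\infty$ that avoids the tracts. The components of the preimage of $W$ minus this arc are the \emph{fundamental domains}.

\begin{defn}[External address, potential]
The \emph{address} $\underline s$ of $z\in J_{R_0}$ is the sequence of fundamental domains containing the points $f_0^n(z)$. Let $T_n$ be the corresponding tracts, and put $F_0(t)=t$, $F_{n+1}=M_{T_n}\circ F_n$. Let $t_{\underline s}$ be the infimum of all $t$ such that $F_n(t)\ge R_0$ for all $n$ and $F_n(t)\to\infty$. The \emph{potential} of $z$ is
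$$t(z)=\sup\{t:\abs{f_0^n(z)}\ge F_n(t)\text{ for all }n\}.$$
We say that $z$ \emph{escapes with a potential} if $t(z)>t_{\underline s}$.
\end{defn}

The functions $F_n$ replace the iterates of $e^t-1$ used for the exponential family.

\begin{lmm}[Growth of $F_n$]\label{lem:growth}
If $t_{\underline s}<t<t'$, then $\log F_n(t')/\log F_n(t)\to\infty$ and $\frac1n\log\log F_n(t')\to\infty$.
\end{lmm}
\begin{proof}
Put $x_n=\log F_n(t)\ge8$ and $d_n=\log F_n(t')-x_n$. By \eqref{eq:M}, $x_{n+1}+d_{n+1}\ge x_{n+1}e^{d_n/2}$. Hence $d_n\ge4^nd_0$, and both claims follow from the same inequality.
\end{proof}

A \emph{ray tail} is a curve to $\infty$ that is mapped by every iterate injectively onto a curve to $\infty$, and on which the iterates tend to $\infty$ uniformly.

\subsection{Quasiconformal maps}
We use three standard facts; see \cite{A,GL,Rei}.

(Q1) If a ring domain of modulus $m$ separates two continua, their distance is at least $ce^{-C/m}$ times the smaller diameter. The constants are absolute.

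(Q2) A $K$-\qc\ self-map $\omega$ of $\D$ fixing $0$ satisfies $\abs{\omega(z)}\ge(\abs z/16)^K$.

(Q3) A \emph{field} is a continuous time-dependent vector field $V(u,z)$ on $[0,1]\times\C$ for which
$$\|\db V\|:=\sup_u\|\db V(u,\cdot)\|_{L^\infty}\qquad\text{and}\qquad \abs V:=\sup_{u,\,\abs z\ge2}\frac{\abs{V(u,z)}}{\abs z\log\abs z}$$
are finite. A field has a unique flow, and its time-one map $E(V)$ is $e^{2\|\db V\|}$-\qc. Conversely, a $K$-\qc\ map fixing two given points equals $E(V)$, with $\|\db V\|$ and $\abs V$ bounded in terms of $K$ and the two points. The flow is obtained by scaling the Beltrami coefficient.

\subsection{\tei\ theory and quadratic differentials}
For a discrete closed set $Y\subset\C$, let $\T(Y)$ be the set of \qc\ maps of $\C$ modulo affine post-composition and isotopy relative to $Y$. Let $K_Y(\varphi,\psi)$ be the least dilatation of a map $\chi$ such that $\chi\circ\varphi$ is isotopic to $\psi$ relative to $Y$. The \tei\ distance is $\log K_Y$. We have \cite{Mi}
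\begin{equation}\label{eq:finite}
K_Y=\sup\{K_{Y'}:Y'\subset Y\text{ finite}\}.
\end{equation}
Indeed, a limit of extremal maps for an exhaustion of $Y$ acts correctly on the homotopy class of every closed curve in $\C\setminus Y$, so it lies in the correct isotopy class \cite{HMV}.

For finite $Y$ the extremal map, of dilatation $K'>1$, stretches the horizontal direction of a rational quadratic differential $q$ with $\|q\|=\int\abs q=1$. Every homotopic map $\chi$, with pointwise dilatation $K_\chi$, satisfies the Reich--Strebel inequality \cite{GL}
\begin{equation}\label{eq:RS}
K'\le\int K_\chi\abs q.
\end{equation}
A simple closed curve transverse to the vertical foliation of $q$ minimizes $\int\abs{\Re\sqrt q}$ in its homotopy class in the complement of the marked points \cite[Expos\'e 5]{FLP}.

\begin{lmm}[Closed transversals]\label{lem:trans}
Let $q\neq0$ be an integrable meromorphic quadratic differential on $\C$. There is a simple closed curve transverse to its vertical foliation that avoids the zeros, the poles and a given discrete set.
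\end{lmm}
\begin{proof}
We recall why trajectories are recurrent, cf.\ \cite{MS}. By integrability there are arbitrarily large circles of arbitrarily small $\abs q^{1/2}$-length. Consider the horizontal rays that leave a short vertical segment and never return. The unbounded ones cross all these circles, so they have measure zero. Those of infinite length have measure zero because the area is finite. The others end at zeros or poles and are countable. By Poincar\'e recurrence some horizontal trajectory returns arbitrarily close to its starting point, with the same direction.

Closing it up gives a closed transversal, which we put in general position. At a double point both strands are graphs over the horizontal axis. Replace them by their maximum and minimum, moved slightly apart, and take one component of the result.
\end{proof}

\section{Setup of Thurston iteration}

\subsection{Admissible models}
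Let $f=\lambda\circ f_0$ be a model. Its singular set $S$ is the image under $\lambda$ of that of $f_0$. The points of $P=\bigcup_{n\ge0}f^n(S)$ are the \emph{marked points}. We write $a_n=f^n(a)$.

\begin{defn}[Scale, tail]
Let $a_n\to\infty$. A \emph{scale} for $a$ is a sequence $r_n\to\infty$, defined for large $n$, such that $\log\abs{a_n}/\log r_n\to\infty$ and the component of $f^{-1}(W_{r_{n+1}})$ containing $a_n$ lies in $W_{r_n}$.

The components $U_n$ of $f^{-n}(W_{r_n})$ containing $a$ then decrease with $n$. The \emph{tail} $L(a)$ is the intersection of these sets over all scales and all large $n$.
\end{defn}

The termwise maximum of two scales is a scale.

\begin{defn}[Admissible model]\label{def:adm}
A model is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $\frac1n\log\log\abs{a_n}\to\infty$ for every $a\in S$;
\item[(A2)] every $a\in S$, and hence every marked point, has a scale;
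\item[(A3)] there are no distinct $a,b\in P$ with $a\in L(b)$ and $b\in L(a)$.
\end{enumerate}
\end{defn}

\begin{lmm}[Captures are admissible]\label{lem:capture}
Under the hypotheses of Theorem~\ref{thm:class}, the model $f=\lambda\circ f_0$ is admissible.
\end{lmm}
\begin{proof}
The set $P$ is the union of the $f_0$-orbits of the $z_i$. If $t_{\underline s}<t<t(z)$, then Lemma~\ref{lem:growth} and the definition of $M_T$ show that $F_n(t)$ is a scale for $z$. This gives (A2), and the same lemma gives (A1).

Suppose that $a\ne b$ violate (A3), and fix a scale for $a$. For large $n$ the connected set $f^n(U_{n+2})$ contains $a_n$ and $b_n$, and its image lies in $W$ and in a tract. So it lies in one fundamental domain. Hence, for large $m$, the points $a_m,b_m$ have the same address and therefore different potentials, say $t(b_m)<t<t(a_m)$. Then $\abs{b_{m+n}}\le F_n(t)$ for one $n$, and so for all larger $n$. The scale $F_n(t)$ shows that $b\notin L(a)$, a contradiction.
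\end{proof}

\begin{remark}
Inequality \eqref{eq:M} also holds for the maximum modulus $M$ of $f_0$, so the proof works with $M^n$ in place of $F_n$. In particular, Theorem~\ref{thm:main} applies to all singular orbits in the fast escaping set with pairwise different addresses.
\end{remark}

From now on $f$ is an admissible model. After one more conjugation by $z\mapsto cz$, we assume that $\lambda$ is the identity outside $\D$. Then $S\subset\D$, and $f=f_0$ on $f^{-1}(W)$.

When $\abs{a_j}>1$, let $V_j(a)$ be the component of $f^{-j}(W_{\abs{a_j}^{1/8}})$ containing $a$. Preimage components of simply connected domains under entire functions are simply connected. Hence all components of $f^{-j}(W_r)$ with $j\ge1$ and $r\ge1$ are simply connected.

\begin{lmm}[The domains $V_j(a)$]\label{lem:V}\leavevmode
\begin{enumerate}
\item For every disk $D$ there is a finite $P'\subset P$ such that $V_j(a)\cap D=\emptyset$ for all $a\in P\setminus P'$ and $j\ge0$.
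\item For every finite $P'\subset P$ there are simply connected domains $U_a$, $a\in P'$, bounded by a locally finite graph, such that $V_j(a)\subset U_a$ for large $j$. The set $P'$ can be ordered so that, whenever $a$ precedes $b$, we have $b\notin U_a$, and either $U_a\subset U_b$ or $U_a\cap U_b=\emptyset$.
\item For all large $j$ and all $a\in P$ the following holds. If $B\ni a_j$ is a Jordan domain in $\{\abs{a_j}^{1/8}<\abs z<\abs{a_j}^8\}$, then the component of $f^{-j}(B)$ containing $a$ is a finite cover of $B$, branched at most at $a$.
\end{enumerate}
\end{lmm}
\begin{proof}
(1) If $(r_n)$ is a scale for $a\in S$, then $V_j(a_n)\subset W_{r_n}$ for all large $n$ and all $j$.

(2) By (A3), after taking maxima of scales, there are scales $r_n(a)$ and a single $n$ such that no two points of $P'$ lie in each other's domains $U_a:=U_n$. Order $P'$ by decreasing $r_n(a)$. The $U_a$ are components of superlevel sets of the same function $\abs{f^n}$. So if $a$ precedes $b$ and $U_a$ meets $U_b$, then $U_a\subset U_b$. In this case $a\in U_b$, whence $b\notin U_a$. Finally $\abs{a_j}^{1/8}\ge r_j(a)$ for large $j$.

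(3) Pull $B$ back along the orbit of $a$. It suffices to show that for $1\le i\le j$ the domain obtained at $a_i$ contains no singular value $v\ne a_i$. Suppose this fails for infinitely many $j$. By (1) there are finitely many possibilities for $(a,i)$. So we find fixed $b\in P$ and $v\in S\setminus\{b\}$ such that $v\in V_n(b)$ and $\abs{v_n}<\abs{b_n}^8$ for infinitely many $n$. The first relation gives $v\in L(b)$. By the second, every scale for $v$ satisfies $r_n\le\abs{b_n}^{1/8}$ for infinitely many of these $n$, so $b\in L(v)$. This contradicts (A3).
\end{proof}

\subsection{Thurston iteration}
Choose $p_0\in P$ such that $p_0$ and $p_1=f(p_0)$ lie in $W$, and put $Q_0=S\cup\{p_0,p_1,f(p_1)\}$. A homeomorphism is \emph{normalized} if it fixes $p_0$ and $p_1$. For a \qc\ map $\varphi$ there is a unique normalized $\tilde\varphi$ such that $g=\varphi\circ f\circ\tilde\varphi^{-1}$ is entire. We put $\T_f=\T(P)$, $\sigma[\varphi]=[\tilde\varphi]$ and
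$$x_t=\sigma^t[\id],\qquad t=0,1,2,\dots$$
The map $\sigma$ does not increase $K_P$. It fixes $[\varphi]$ exactly when $\varphi,\tilde\varphi$ form a Thurston equivalence between $f$ and $g$, that is, when they are isotopic relative to $P$ up to an affine map.

For normalized $\varphi$ the function $g=g_y$ depends only on the class $y$ of $\varphi$ in $\T(Q_0)$, and it depends on $y$ holomorphically \cite{EL}. For $y_*=[\lambda^{-1}]$ we have $g_{y_*}=f_0$. The \emph{$j$-th lift} of $\varphi$ is the normalized map $\psi$ for which $\varphi\circ f^j\circ\psi^{-1}$ is entire.

\begin{lmm}[Lifts of convergent maps]\label{lem:lifts}
If \qc\ maps $h_N$ converge to a homeomorphism $H$, then a subsequence of their $j$-th lifts converges to a homeomorphism.
\end{lmm}
\begin{proof}
Let $Y$ be a finite set with at least two points that contains the singular values of $f^j$. Choose a \qc\ map $u$ isotopic to $H$ relative to $Y$, and uniformly \qc\ maps $u_N\to u$ with $u_N=h_N$ on $Y$. The maps $u_N^{-1}\circ h_N$ fix $Y$ and converge to $u^{-1}\circ H$. For large $N$ they are isotopic to the identity relative to $Y$. So they lift through $f^j$ to a convergent sequence of homeomorphisms of $\C$. Composing with the $j$-th lifts of the $u_N$, which are uniformly \qc, gives the $j$-th lifts of the $h_N$ up to bounded affine maps.
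\end{proof}

\section{Contraction of $\sigma$}

We need contraction only on finite subsets of $P$.

\begin{thm}[Contraction on finite subsets]\label{thm:contr}
Suppose that $\sigma$ has a bounded orbit. Then $K_{P'}(\sigma^nx,\sigma^nx')\to1$ for all $x,x'\in\T_f$ and all finite $P'\subset P$.
\end{thm}
\begin{proof}
Join $x$ to $x'$ by a smooth path. All its images under $\sigma^n$ lie in one bounded set. Their points have normalized $K$-\qc\ representatives, and the associated entire functions lie in a compact family $\mathcal G$ of transcendental functions.

Take a point of the $n$-th image. Denote by $\varphi_0$ its representative, and by $\varphi_1,\dots,\varphi_n$ those of its predecessors. Let $g_i=\varphi_{i+1}\circ f\circ\varphi_i^{-1}\in\mathcal G$, where each $\varphi_i$ is the lift of $\varphi_{i+1}$. Let $q_0$ be a quadratic differential of norm $1$ with poles in $\varphi_0(P')\cup\{\infty\}$, and put $q_{i+1}=(g_i)_*q_i$. The coderivative of $\sigma$ is the push-forward \cite{DH,HSS}. So it suffices to show that $\|q_n\|\to0$, uniformly in all choices.

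We claim that the $q_i$ lie in a fixed compact subset of $L^1(\C)$. They are rational and integrable. For $b\in P$ put $w=\varphi_i(b)$ and
$$\omega_i(b)=\abs{\operatorname{Res}_wq_i}\cdot\abs w\log\abs w.$$
All but finitely many $b\in P$ are regular values with exactly one preimage $b^-\in P$. For them, the residue of $q_{i+1}$ at $\varphi_{i+1}(b)$ is that of $q_i$ at $\varphi_i(b^-)$ divided by $g_i'(\varphi_i(b^-))$. Up to a rescaling, \eqref{eq:EL} holds uniformly in $\mathcal G$. Hence $\omega_{i+1}(b)\le\omega_i(b^-)/2$ for $b$ outside a fixed finite set $P''\supset P'$. The residues at $\varphi_i(P'')$ are bounded, because $\|q_i\|\le1$ and these points are uniformly isolated in $\varphi_i(P)$. So $\omega_i(b)\le C2^{-l}$ when $b$ is $l$ steps past $P''$. Now
$$q_i=\sum_{w\ne p_0,p_1}(\operatorname{Res}_wq_i)\,e_w,\qquad e_w=\frac{(w-p_0)(w-p_1)\,dz^2}{(z-p_0)(z-p_1)(z-w)},$$
and $\|e_w\|=O(\abs w\log\abs w)$. The claim follows. All limits of the $q_i$ are meromorphic in $\C$.

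Let $g\in\mathcal G$, and let $q\ne0$ be such a limit. Suppose that $\|g_*q\|=\|q\|$. Then the contributions of any two inverse branches of $g$ to $g_*q$ have a positive, hence constant, ratio. So $q=c\,g^*g_*q$ on the connected set over the regular values, and $\|q\|=\infty$ because $g$ has infinite degree. This is a contradiction. Thus two branches cancel partially on some disk, and this persists for nearby pairs $(g,q)$. By compactness, for every $\epsilon>0$ there is $c>0$ such that $\|q_i\|\ge\epsilon$ implies $\|q_{i+1}\|\le\|q_i\|-c$. Hence $\|q_n\|<\epsilon$ for $n>1/c$.
\end{proof}

\section{Maps close to the identity}\label{sec:B}

Let $K_\lambda$ be the dilatation of $\lambda$, and put $L=8K_\lambda$.

\begin{lmm}[Cutting off]\label{lem:cut}
There is a constant $C_1$ with the following property. For every $R\ge R_0$ and every $L$-\qc\ map $w$ fixing $0$ and $1$, there is a field $V_0$ vanishing on $\D_R$, with $\abs{V_0},\|\db V_0\|\le C_1$, such that $E(V_0)=w$ outside a disk depending only on $L$ and $R$.
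\end{lmm}
\begin{proof}
Write $w=E(V)$ by (Q3). Multiply $V$ by the function that is $0$ on $\D_R$, is $1$ on $W_{R^2}$, and is linear in $\log\abs z$ in between. Its gradient is at most $2/(\abs z\log\abs z)$, which gives the bounds. Flow lines in $W_2$ have bounded hyperbolic length, so those starting far enough out stay in $W_{R^2}$.
\end{proof}

We now fix some data. Let $Q\supset Q_0$ be a finite subset of $P$ such that $P\setminus Q$ is forward invariant and lies in $W_{2R_0}$. Let $\theta:\C\to[0,1]$ be smooth, equal to $0$ on $\D_{R_0}\cup Q$, and equal to $1$ near $P\setminus Q$ and near $\infty$. Let $Q'=\{a\in Q:f(a)\notin Q\}$. Around the points $a\in Q'$ choose disjoint round disks $O_a$ that avoid $\{\theta=1\}$ and $Q\setminus\{a\}$. Choose $\delta\in(0,\log2)$ so small that
\begin{itemize}
\item $\theta=1$ on the closed hyperbolic $\delta$-neighborhood of $P\setminus Q$;
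\item for $a\in Q'$, every path from $f(a)$ of hyperbolic length at most $\delta$ lifts to a path from $a$ inside the disk concentric with $O_a$ and ten times smaller.
\end{itemize}
Finally put $A=C_1+\sup\abs{\db\theta(z)}\,\abs z\log\abs z$.

\begin{defn}[$\B$ and $\kappa$]
For $i\ge1$ let $\mathcal V_i$ be the set of fields $V$ vanishing on $\D_{R_0}\cup Q$ with $\abs V\le2^{-i}\delta$ and $\|\db V\|\le iA$. Put
$$\B=\{E(V_1)\circ\dots\circ E(V_n):n\ge0,\ V_i\in\mathcal V_i\},\qquad \kappa(x)=\inf_{h\in\B}K_P(h,x).$$
\end{defn}

Thus $\kappa(x)<K$ implies that $x=[\chi\circ h]$ with $h\in\B$ and a $K$-\qc\ map $\chi$. Every $h\in\B$ fixes $\D_{R_0}\cup Q$ pointwise and moves points by hyperbolic distance at most $\delta$. In particular
\begin{equation}\label{eq:disp}
\abs z^{1/2}\le\abs{h^{\pm1}(z)}\le\abs z^2\qquad(z\in W).
\end{equation}

\begin{lmm}[Compactness]\label{lem:compact}
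Every sequence in $\B$ has a subsequence converging to a homeomorphism.
\end{lmm}
\begin{proof}
For each $i$ the $i$-th factors are uniformly \qc, so we may assume that they converge. The composition of the factors after the $n$-th moves points by at most $2^{-n}\delta$. So the maps and their inverses both converge.
\end{proof}

\begin{lmm}[Absorption]\label{lem:absorb}
There is $R$ with the following property. If $h\in\B$ and $V_0$ is a field vanishing on $\D_R$ with $\abs{V_0},\|\db V_0\|\le C_1$, then
$$\kappa\big(\sigma[E(V_0)\circ h]\big)\le2K_\lambda.$$
\end{lmm}
\begin{proof}
Choose $R$ so that $\D_R$ contains $Q$ and the $\delta$-neighborhood of $f(Q')$, and so that $\abs{f(z)}\ge R$ implies $\log\abs z\ge4C_1/\delta$. Write $h=E(V_1)\circ\dots\circ E(V_n)$.

For $0\le i\le n$ put $f^*V_i=(V_i\circ f)/f'$ on $f^{-1}(W)$, and $f^*V_i=0$ elsewhere. This is a field with $\|\db f^*V_i\|=\|\db V_i\|$, and its flow is a lift of the flow of $V_i$. By \eqref{eq:EL},
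$$\abs{f^*V_i(u,z)}\le2\abs{V_i}\,\abs z.$$
So on $W_{R_0}$ its hyperbolic size is at most $\abs{V_i}/4$, and for $i=0$ it is at most $\delta/2$. It follows that $\theta f^*V_i\in\mathcal V_{i+1}$. Put
$$l=E(f^*V_0)\circ\dots\circ E(f^*V_n),\qquad h^+=E(\theta f^*V_0)\circ\dots\circ E(\theta f^*V_n)\in\B.$$
We have $E(V_0)\circ h\circ f\circ l^{-1}=f$, and $f$ is $K_\lambda$-quasiregular. Hence $K_P(l,\sigma[E(V_0)\circ h])\le K_\lambda$.

The flows give isotopies from the identity to $l$ and to $h^+$. We compare the tracks of the marked points. Under the first isotopy a point of $P\setminus Q$ travels a distance at most $\delta/4+\delta/2$, so it stays where $\theta=1$. Its two tracks therefore coincide. Points of $Q\setminus Q'$ do not move. A point $a\in Q'$ is fixed by the second isotopy, and under the first it stays in the small disk concentric with $O_a$.

Move these points back to the centers by a continuous family of $2$-\qc\ maps supported in $\bigcup O_a$. The corrected first isotopy has the same tracks on $P$ as the second, so their endpoints are isotopic relative to $P$. Thus $K_P(h^+,l)\le2$.
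\end{proof}

\section{Spiders with short legs}\label{sec:spiders}

A \emph{leg} at $a\in P$ consists of a closed Jordan domain with $a$ in its interior, called the \emph{foot}, and a simple arc that starts on the boundary of the foot and otherwise avoids it. Suppose that $\psi$ is a homeomorphism and $\rho$ is a conformal metric. The \emph{length} of a curve $\gamma$ then means the $\rho$-length of $\psi(\gamma)$. The length of a leg is the length of its arc plus that of the boundary of its foot. In this section $\rho=\abs q^{1/2}$ for a rational quadratic differential $q$ with poles in $\psi(P)\cup\{\infty\}$.

\begin{lmm}[Short legs]\label{lem:leg}
Let $j$ be large, independently of $a\in P$, and let $D$ be a disk. Let $h\in\B$, let $\chi$ be $K$-\qc, let $\psi$ be the $j$-th lift of $\chi\circ h$, and let $\rho$ have area $1/K$. Then $V_j(a)$ contains a leg at $a$ that ends outside $D$ and has length at most
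$$C(\log\abs{a_j})^{-1/2}+o(1).$$
Here $C$ is absolute, and $o(1)\to0$ as $K\to\infty$ for fixed $a,j,D$, uniformly in $h,\chi,\rho$.
\end{lmm}
\begin{proof}
Put $G=\chi\circ h\circ f^j\circ\psi^{-1}$, $s=\abs{h(a_j)}$ and $Z=\chi(W_{\sqrt s})$. Let $\zeta:Z\to W$ be conformal with $\zeta(\infty)=\infty$, and let $p\in\mathbb H$ be a logarithm of $\zeta\chi h(a_j)$.

The annuli $\{\sqrt s<\abs z<s\}$ and $\{s<\abs z<s^2\}$ have images under $\zeta\circ\chi$ of modulus at least $(\log s)/(4\pi K)$. The first image separates $e^p$ from the unit circle. The second separates a continuum containing $\overline\D$ and $e^p$ from the outside of $\zeta\chi(\{\sqrt s<\abs z<s^2\})$. By (Q1), for some
$$\eta\ge c\exp(-CK/\log s),\qquad\eta<1,$$
the disk $\Delta_p=\{\abs{\xi-p}<\eta\}$ lies in $\mathbb H$ and is mapped by $\exp$ injectively into $\zeta\chi(\{\sqrt s<\abs z<s^2\})$.

Choose $R'>\abs{a_j}^2$, independent of $h$, with $h(f^j(D))\subset\D_{R'}$. By (Q2), $\log\abs{\zeta\circ\chi}\le X:=K\log(16R')$ on $\D_{R'}\cap W_{\sqrt s}$.

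Let $\tilde Z$ be the component of $G^{-1}(Z)$ containing $\psi(a)$. It is simply connected, and it lies in $\psi(V_j(a))$ by \eqref{eq:disp}. Hence there is a holomorphic map $\Gamma=\log\circ\,\zeta\circ G:\tilde Z\to\mathbb H$ with $\Gamma(\psi(a))=p$. It is a covering over the complement of a discrete set. Define a metric $\rho'$ on $\mathbb H$ by
$$\rho'(\xi)^2=\sum_{\Gamma(z)=\xi}\rho(z)^2/\abs{\Gamma'(z)}^2.$$
Its area is at most $1/K$, and the $\rho'$-length of a path bounds the $\rho$-length of each of its lifts.

By the Cauchy--Schwarz inequality, some circle $\abs{\xi-p}=u_0$ with $\eta/2<u_0<\eta$ has $\rho'$-length at most $C/\sqrt K$. By \eqref{eq:disp} and Lemma~\ref{lem:V}(3), the component of $\Gamma^{-1}(\{\abs{\xi-p}\le u_0\})$ containing $\psi(a)$ is a closed Jordan domain. It covers this disk with degree equal to the local degree of $f^j$ at $a$. This is the foot, and its boundary has length $o(1)$.

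By Cauchy--Schwarz again, one of the segments $\{p+ue^{i\alpha}:u_0\le u\le2X\}$ with $\abs\alpha<\pi/4$ avoids the singular values of $\Gamma$ and has squared $\rho'$-length at most
$$\frac CK\log\frac{4X}{\eta}\le\frac C{\log s}+\frac{C\log\big(CK\log(16R')\big)}K.$$
Lift it from the boundary of the foot. The segment ends where $\Re\xi>X$, so the lift ends outside $\psi(D)$. Since $\log s\ge\frac12\log\abs{a_j}$, the lemma follows.
\end{proof}

The growth of $f_0$ has entered only through $R'$.

\begin{thm}[Fixed curves are short]\label{thm:short}
Let $t_N\to\infty$ and $K_N\to\infty$, and suppose that $\kappa(x_t)<K_N$ for all $t\le t_N$. Let $\rho_N$ be metrics as above, of area $1/K_N$, on the planes representing $x_{t_N}$. For a simple closed curve $\gamma\subset\C\setminus P$, let $\ell_N$ be the infimum of the lengths of curves homotopic to $\gamma$ in $\C\setminus P$. Then $\liminf\ell_N=0$.
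\end{thm}
\begin{proof}
Choose a closed disk $D_1$ with $\gamma$ in its interior, and take $P'$ and the domains $U_a$ from Lemma~\ref{lem:V}. After a small isotopy, $\gamma$ meets $\bigcup\partial U_a$ in a finite number $b$ of points. Put $\nu=\abs{P'}$. These data are now fixed.

Let $\epsilon>0$. By (A1) we can fix a large $j$ with
$$\sum_{a\in P}C(\log\abs{a_j})^{-1/2}<\epsilon.$$
Write $x_{t_N-j}=[\chi_N\circ h_N]$ with $h_N\in\B$ and $K_N$-\qc\ maps $\chi_N$. We represent $x_{t_N}$ by the $j$-th lift $\psi_N$ of $\chi_N\circ h_N$.

\smallskip
\emph{Step 1: the body of the spider.} We have $\psi_N=\tilde\chi_N\circ\tilde h_N$, where $\tilde h_N$ is the $j$-th lift of $h_N$ and $\tilde\chi_N$ is $K_N$-\qc. By Lemmas~\ref{lem:compact} and~\ref{lem:lifts} we may assume that $\tilde h_N$ converges to a homeomorphism. So there is a round annulus $\mathbb A$ of modulus greater than $\epsilon^{-2}$ such that, for large $N$, the annulus $\tilde h_N^{-1}(\mathbb A)$ surrounds $D_1$ and lies in a fixed disk $D_2$. The modulus of $\tilde\chi_N(\mathbb A)$ exceeds $1/(\epsilon^2K_N)$. Hence there is a Jordan domain $\Delta$ with $D_1\subset\Delta\subset D_2$ whose boundary has length less than $\epsilon$.

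For each of the finitely many $a\in P\cap\Delta$, take a leg in $V_j(a)$ that ends outside $D_2$. By Lemma~\ref{lem:leg}, for large $N$ these legs and $\partial\Delta$ have total length less than $3\epsilon$. The metric is continuous away from the marked points. So we may assume that the $\psi_N$-images of all these curves are polygonal, are in general position and avoid $\psi_N(P)$.

Let $X_0$ be the union of $\C\setminus\Delta$ and the legs at the points of $(P\cap\Delta)\setminus P'$. It is closed, connected and disjoint from $\gamma$, and its interior contains $P\setminus P'$.

\smallskip
\emph{Step 2: adding the other legs.} We treat the points of $P'$ one at a time, in the order of Lemma~\ref{lem:V}(2). This produces connected sets $X_0\subset X_1\subset\dots\subset X_\nu$, where the interior of $X_k$ contains the first $k$ points. It also produces simple closed curves $\gamma_k$ isotopic to $\gamma_0=\gamma$ that avoid the interior of $X_k$ and meet $X_k$ in $n_k$ points. The curve $\gamma_k$ has the same intersections as $\gamma$ with $\partial U_a$ for every untreated $a$.

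Let $a$ be the next point. If $a\in X_k$, we change nothing. Otherwise let $\Omega$ be the component of $U_a\setminus X_k$ containing $a$. It is simply connected, and by the choice of the order, $a$ is its only marked point.

We first make the leg at $a$ lie in $\Omega$, except for its endpoint, which is to lie on $X_k$. If the foot misses $X_k$, cut the arc at its first point on $X_k$. If not, consider the component containing $a$ of the interior of the foot minus $X_k$. It is a simply connected polygonal domain adjacent to $X_k$. Take as a new foot a Jordan domain inside it whose boundary runs close to the boundary of the component, and join this foot to $X_k$ by a very short arc. In either case the total length of all our curves grows by a factor of at most $4$. Let $X_{k+1}$ be the union of $X_k$ and the new leg.

If $\gamma_k\subset\Omega$, then $\gamma$ is trivial or surrounds just one marked point, and $\ell_N=0$. Otherwise $\gamma_k\cap\Omega$ consists of at most $n_k+b$ disjoint crosscuts of $\Omega$. In a once-punctured disk, such a system of crosscuts can be isotoped, with endpoints fixed, to avoid the foot and to cross the arc at most once each. This defines $\gamma_{k+1}$, and $n_{k+1}\le2n_k+b$. The isotopy takes place in $U_a$, which does not meet the boundaries of the later domains.

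\smallskip
\emph{Step 3: conclusion.} We have $n_\nu\le2^\nu b$. The interior of $X_\nu$ contains $P$, and $\partial X_\nu$ has length at most $4^\nu\cdot3\epsilon$. The components of $\C\setminus X_\nu$ are simply connected, and the walk around each has length at most twice that of $\partial X_\nu$. The curve $\gamma_\nu$ consists of at most $2^\nu b$ arcs, each inside one component. Homotope each arc into the walk around its component. We obtain
$$\ell_N\le6\cdot8^\nu b\,\epsilon$$
for all large $N$ in our subsequence. Since $\nu$ and $b$ do not depend on $\epsilon$, the theorem follows.
\end{proof}

\section{Bounded orbits}

We first bound $\kappa$, and then the \tei\ distance.

\begin{thm}[A priori bound]\label{thm:kappa}
The sequence $\kappa(x_t)$ is bounded.
\end{thm}
\begin{proof}
Suppose not. Then there are $t_N\to\infty$ such that $K_N:=\kappa(x_{t_N+1})\to\infty$ and $\kappa(x_t)<K_N$ for all $t\le t_N$. Write $x_{t_N}=[\varphi_N]$, where $\varphi_N=\chi_N\circ h_N$, $h_N\in\B$, and $\chi_N$ is $K_N$-\qc. Factor $\chi_N=\chi_N'\circ w_N$, where $w_N$ is $L$-\qc\ and fixes $0,1$, and $\chi'_N$ is $(K_N/L)$-\qc. Apply Lemma~\ref{lem:cut} to $w_N$, with $R$ from Lemma~\ref{lem:absorb}. Call the resulting field $V_0^N$, and put $z_N=E(V_0^N)\circ h_N$. We claim that
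\begin{equation}\label{eq:gain}
K_P(z_N,\varphi_N)\le2K_N/L\qquad\text{for large }N.
\end{equation}
Since $\sigma$ does not increase $K_P$, this and Lemma~\ref{lem:absorb} give
$$K_N=\kappa(x_{t_N+1})\le2K_\lambda\cdot2K_N/L=K_N/2,$$
a contradiction.

Suppose that \eqref{eq:gain} fails along a subsequence. By \eqref{eq:finite} there are finite sets $P_N\subset P$ with $K'_N:=K_{P_N}(z_N,\varphi_N)>2K_N/L$. Let $\tau_N$ be the extremal map, and $q_N$ its initial quadratic differential, of norm $1$. The map
$$\varphi_N\circ z_N^{-1}=\chi_N'\circ w_N\circ E(V_0^N)^{-1}$$
has dilatation at most $K_N/L$ outside a fixed disk $D$, and at most $e^{2C_1}K_N$ inside it. By \eqref{eq:RS},
$$\frac{2K_N}L<\frac{K_N}L+e^{2C_1}K_N\int_D\abs{q_N}.$$
So the masses $\int_D\abs{q_N}$ are bounded below.

By Lemma~\ref{lem:compact} we may assume that $z_N$ converges to a homeomorphism $z_\infty$, and that $q_N$ converges away from the discrete set $z_\infty(P)$ to a differential $q$. Near each point of this set $q_N$ has at most one pole, which is simple. So the convergence holds in $L^1(D)$, and $q$ is meromorphic, integrable and nonzero.

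Lemma~\ref{lem:trans} gives a simple closed curve $\gamma^*\subset\C\setminus z_\infty(P)$ transverse to the vertical foliation of $q$. Put $\gamma=z_\infty^{-1}(\gamma^*)$. For large $N$ the curve $\gamma^*$ is also transverse for $q_N$, and it is homotopic to $z_N(\gamma)$ in $\C\setminus z_N(P)$. Hence there is $c>0$ such that $\int\abs{\Re\sqrt{q_N}}\ge c$ along every curve homotopic to $z_N(\gamma)$ in $\C\setminus z_N(P_N)$.

Let $q'_N$ be the terminal differential of $\tau_N$, of norm $1$. The map $\tau_N$ multiplies horizontal lengths by $\sqrt{K'_N}$. So in the metric $\rho_N=\abs{q_N'/K_N}^{1/2}$, whose area is $1/K_N$, every curve homotopic to $\varphi_N(\gamma)$ has length at least $c\sqrt{K'_N/K_N}\ge c\sqrt{2/L}$. This contradicts Theorem~\ref{thm:short}.
\end{proof}

By Lemma~\ref{lem:compact}, the orbit $(x_t)$ is now bounded in $\T(P')$ for every finite $P'\subset P$. To make the bound uniform in $P'$, we use that points near $\infty$ depend holomorphically on the preceding parameters.

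\begin{lmm}[Motion near $\infty$]\label{lem:motion}
Let $B\subset\T(Q_0)$ be a ball centered at $y_*$. There are constants $R_1,C$ and injective maps $\Theta_{\mathbf y}:J_{R_1}\to\C$, for $\mathbf y=(y_1,y_2,\dots)\in B^{\mathbb N}$, such that
\begin{enumerate}
\item $g_{y_1}\circ\Theta_{(y_1,y_2,\dots)}=\Theta_{(y_2,y_3,\dots)}\circ f$ and $\Theta_{(y_*,y_*,\dots)}=\id$;
\item $\abs{\Theta_{\mathbf y}(z)}\ge\abs z^{1/C}$, and $\Theta_{\mathbf y}(z)$ is not a singular value of any $g_y$, $y\in B$;
\item $\Theta_{\mathbf y}(z)$ is continuous in $\mathbf y$ for the product topology, and holomorphic in any finite number of the variables.
\end{enumerate}
\end{lmm}
\begin{proof}
Let $\alpha_y$ be the normalized \tei\ map with $y=[\alpha_y\circ\lambda^{-1}]$. Then $g_y=\alpha_y\circ f_0\circ\beta_y^{-1}$. The maps $\alpha_y,\beta_y$ are normalized, uniformly \qc, continuous in $y$, and equal to the identity for $y=y_*$. Near $\infty$ they have lifts $\hat\alpha_y,\hat\beta_y$ by the exponential, continuous in $y$ and equal to the identity at $y_*$. By (Q3) these lifts and their inverses move points of large real part by hyperbolic distance at most some $C_2$.

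Let $\hat f$ be a logarithmic transform of $f_0$. It maps each component of $\exp^{-1}(f_0^{-1}(W))$ conformally onto $\mathbb H$. For $z\in J_{R_1}$ choose a logarithm $\xi_0$, and put $\xi_{n+1}=\hat f(\xi_n)$. Let $\Lambda_n$ be the inverse branch of $\hat f$ with $\Lambda_n(\xi_{n+1})=\xi_n$. By \eqref{eq:EL}, if $R_1$ is large, then $\Lambda_n$ contracts hyperbolic distances by a factor of at least $2$ on the ball of radius $8C_2$ about $\xi_{n+1}$.

Hence $\Lambda_{n,y}=\hat\beta_y\circ\Lambda_n\circ\hat\alpha_y^{-1}$ maps the ball of radius $4C_2$ about $\xi_{n+1}$ into the ball of radius $3.5\,C_2$ about $\xi_n$. It is a lift of an inverse branch of $g_y$, so it is holomorphic jointly in its argument and in $y$. By the Schwarz lemma the limit
$$\Theta_{\mathbf y}(z)=\exp\Big(\lim_{n\to\infty}\Lambda_{0,y_1}\circ\dots\circ\Lambda_{n-1,y_n}(\xi_n)\Big)$$
exists, uniformly in $\mathbf y$. This gives (1)--(3).

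Suppose that $\Theta_{\mathbf y}(z)=\Theta_{\mathbf y}(z')$, and choose $\xi_0,\xi_0'$ so that the two limits agree. Apply the maps $\hat\alpha_{y_n}\circ\hat f\circ\hat\beta_{y_n}^{-1}$ successively. We find that for every $n$ the points $\xi_n,\xi'_n$ lie in the same component of the domain of $\hat f$, at distance at most $8C_2$. The contraction of the $\Lambda_n$ gives $z=z'$.
\end{proof}

Let $\varphi_u$, $-1\le u\le0$, be an isotopy from $\lambda^{-1}$ to $\id$ through $K_\lambda$-\qc\ maps supported in $\overline\D$; the Alexander trick provides one. Extend it by $\varphi_{u+1}=\tilde\varphi_u$. Then $\varphi_u$ is continuous in $u$, and $[\varphi_t]=x_t$ for integers $t\ge0$. Let $y(u)$ be the class of $\varphi_u$ in $\T(Q_0)$, and put $y(u)=y_*$ for $u\le-1$. Write $\mathbf y(u)=(y(u-1),y(u-2),\dots)$.

The class $[\varphi_u]$ is at a bounded distance from some $x_t$, so $\kappa([\varphi_u])$ is bounded. In particular, all $y(u)$ lie in a ball $B'$ centered at $y_*$. We apply Lemma~\ref{lem:motion} to a larger concentric ball $B$.

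\begin{thm}[Bounded orbit]\label{thm:bounded}
There are constants $K,R$ such that every $x_t$ has a normalized $K$-\qc\ representative that equals $\Theta_{\mathbf y(t)}$ on $J_R$.
\end{thm}
\begin{proof}
First, $\varphi_u=\Theta_{\mathbf y(u)}$ on $J_{R_1}$. This is clear for $u\le0$. Inductively, both sides at $z$ are continuous solutions $\xi(u)$ of $g_{y(u-1)}(\xi)=\varphi_{u-1}(f(z))$, and the right-hand side is a regular value. So they continue to agree.

Since $\kappa([\varphi_u])$ is bounded, \eqref{eq:disp} and (Q3) give $\abs{\varphi_u(a)}\le(\abs a+2)^C$ for all $a\in P$ and all $u$, after increasing $C$. By (A1) the disk $\D_R$ contains $o(\log\log R)$ marked points. So for each $\eta>0$ there are arbitrarily large $R$ with no marked point in $\{R^\eta\le\abs z\le R\}$. Put
$$P_{\rm in}=P\cap\D_R,\qquad J_{\rm out}=J_{R_1}\setminus\D_R.$$
Taking $\eta$ small and $R$ large, we find $r$ such that
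$$P\subset P_{\rm in}\cup J_{\rm out},\qquad\varphi_u(P_{\rm in})\subset\D_{r/2},\qquad\Theta_{\mathbf y}(J_{\rm out})\subset W_r$$
for all $u$ and $\mathbf y$.

Fix $t$. The classes of the maps $\varphi_t$ in $\T(P_{\rm in})$ lie in a compact set. Hence the motion $\varphi_u|_{P_{\rm in}}$, $0\le u\le t$, is homotopic with fixed endpoints to one induced by an isotopy supported in $\D_r$. We can choose its final map $\psi_{\rm in}$ with dilatation bounded independently of $t$.

Next, join $y_*$ to each of $y(t-1),\dots,y(0)$ by the \tei\ disk obtained by multiplying the Beltrami coefficient by a parameter $\tau$. These disks stay in $B$ for $\abs\tau<1+c$, where $c>0$ depends only on $B$ and $B'$. Together with $\Theta$ they define a holomorphic motion of $J_{\rm out}\cup\overline\D_r$ over $\{\abs\tau<1+c\}$ that is constant on $\overline\D_r$. Extend it to $\C$ by S\l odkowski's theorem \cite{Sl}. The map $\psi_{\rm out}$ at $\tau=1$ has dilatation bounded in terms of $c$, and it equals $\Theta_{\mathbf y(t)}$ on $J_{\rm out}$. The product $B^t$ is simply connected, so the path $\tau\in[0,1]$ is homotopic in it to the path $u\mapsto(y(u-1),\dots,y(u-t))$.

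Thus, on each finite subset of $P$, the isotopies leading to $\psi_{\rm out}\circ\psi_{\rm in}$ and to $\varphi_t$ induce homotopic motions. By \eqref{eq:finite}, $\psi_{\rm out}\circ\psi_{\rm in}$ represents $x_t$. Since $J_R\subset J_{\rm out}$, it is the required map.
\end{proof}

\section{Proof of Classification Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\varphi$ be a limit of a subsequence of the representatives from Theorem~\ref{thm:bounded}. It is normalized and $K$-\qc, and the lifts of the representatives converge to $\tilde\varphi$. By Theorem~\ref{thm:contr}, $K_{P'}(x_t,x_{t+1})\to1$ for every finite $P'\subset P$. Hence $K_{P'}(\varphi,\tilde\varphi)=1$, and $\sigma[\varphi]=[\varphi]$ by \eqref{eq:finite}.

Now apply Theorem~\ref{thm:contr} to $[\varphi]$ and an arbitrary point. It shows that every orbit converges to $[\varphi]$ relative to finite subsets. By \eqref{eq:finite} there is no other fixed point. This proves (1). A \qc\ Thurston equivalence defines a fixed point, and the fixed point determines $g=\varphi\circ f\circ\tilde\varphi^{-1}$ up to affine conjugacy. This proves (2).

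Since $\varphi=\tilde\varphi$ on $P$, we have $g\circ\varphi=\varphi\circ f$ there. By (1), $y(t)$ converges to the class $y$ of $\varphi$ in $\T(Q_0)$, and $g=g_y$. By Lemma~\ref{lem:motion}(3), $\varphi=\Theta_{(y,y,\dots)}$ on $J_R$. So $g\circ\varphi=\varphi\circ f$ on $J_R$ by Lemma~\ref{lem:motion}(1).
\end{proof}

\begin{proof}[Proof of Classification Theorem~\ref{thm:class}]
By Lemma~\ref{lem:capture}, Theorem~\ref{thm:main} applies to $f=\lambda\circ f_0$. The function $g=(\varphi\circ\lambda)\circ f_0\circ\tilde\varphi^{-1}$ lies in the parameter space of $f_0$, and its singular values are the points $\varphi(z_i)$. On $P$, and on $J_R$ for large $R$, we have $f=f_0$. So $\varphi$ conjugates $f_0$ to $g$ there. Uniqueness is Theorem~\ref{thm:main}(2).

Finally, let $z_i$ lie on a ray tail $Y$ whose forward images are fixed pointwise by $\lambda$. Then $f^n=f_0^n$ on $Y$, and $f^l(Y)\subset J_R$ for some $l$. Let $\varphi^{(n)}$ be the $n$-th lift of $\varphi=\varphi^{(0)}$. All these maps represent the fixed point, so they agree on $P$ and satisfy $g\circ\varphi^{(n+1)}=\varphi^{(n)}\circ f$. On $Y$ we therefore have
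$$g^n\circ\varphi^{(l)}=\varphi^{(l-n)}\circ f_0^n\quad(n\le l),\qquad g^n\circ\varphi^{(l)}=\varphi\circ f_0^n\quad(n\ge l).$$
Hence $\varphi^{(l)}(Y)$ is a ray tail of $g$, and it contains $\varphi(z_i)$.
\end{proof}

\end{document}
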